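# Sharp Kazhdan constants and Banach fixed points for Aut(Fₙ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Laplacian of $\mathrm{SAut}(F_n)$ with respect to the Nielsen transvections has spectral gap $4n+O(1)$, and that the Kazhdan constant is $\sqrt{2/n}\,(1+O(1/n))$. The Kazhdan constant of $\mathrm{SL}_n(\mathbb Z)$ with respect to elementary matrices has the same asymptotics. We also strengthen property (T) itself: for every uniformly convex Banach space $X$ and all sufficiently large $n$, every affine isometric action of $\mathrm{Aut}(F_n)$ on $X$ has a fixed point. The proofs use no computer calculation.

## 1. Introduction

Let $F_n$ be free on $x_1,\dots,x_n$, and let $G_n=\mathrm{SAut}(F_n)$ be the preimage of $\mathrm{SL}_n(\mathbb Z)$ in $\mathrm{Aut}(F_n)$. It is generated by the set $S_n$ of the $4n(n-1)$ transvections $x_i\mapsto x_ix_j^{\pm1}$ and $x_i\mapsto x_j^{\pm1}x_i$. Their images form the set $\mathcal E_n$ of elementary matrices with off-diagonal entry $\pm1$. Put $\Delta=\sum_{s\in S_n}(1-s)$ and
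$$\lambda_n=\inf\,\langle\Delta\xi,\xi\rangle,\qquad \kappa(G_n,S_n)=\inf\,\max_{s\in S_n}\|s\xi-\xi\|.$$
Both infima are over unit vectors in unitary representations without nonzero invariant vectors. Property (T) means $\lambda_n>0$. Since $\langle\Delta\xi,\xi\rangle=\frac12\sum_s\|s\xi-\xi\|^2$, we have $\kappa(G_n,S_n)^2\ge 2\lambda_n/|S_n|$.

### Previous results

Kaluba, Nowak and Ozawa [KNO] proved that $G_5$ has property (T), with $\kappa(G_5,S_5)>0.18$. Kaluba, Kielak and Nowak [KKN] proved property (T) for $n\ge6$, and Nitsche [N1] for $n=4$. These proofs are computer-assisted. Nitsche [N2], and then Sauer and Schesler [SS], gave qualitative computer-free proofs for all sufficiently large $n$.

The best lower bounds that I know in large rank are those of [KKN]:
$$\kappa(G_n,S_n)^2\ge\frac{1.316\,(n-2)}{6n(n-1)}\quad(n\ge9),\qquad \kappa(\mathrm{SL}_n(\mathbb Z),\mathcal E_n)^2\ge\frac{0.5\,(n-2)}{n(n-1)}\quad(n\ge6).$$
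The first comes from $\lambda_n\ge1.316(n-2)/3\approx0.44\,n$. The second improves on Kassabov [K]. Żuk observed that both Kazhdan constants are at most $\sqrt{2/n}$ (see [K]). Asymptotically, the lower bounds miss this value by factors of about $3$ and $2$.

Property (T) implies the fixed point property on $L^p$ for $1<p\le 2+\varepsilon$, where $\varepsilon>0$ depends on the group [BFGM]. Higher rank simple lattices have the fixed point property on all uniformly convex spaces, by Oppenheim [O] and de Laat and de la Salle [LS]. For $\mathrm{Aut}(F_n)$ I know of no result of this kind beyond the general consequences of property (T).

### New results

**Theorem A.** *There is an absolute constant $C$ such that $\Delta^2\ge(4n-C)\Delta$ in every unitary representation of $G_n$, for every $n\ge2$. Moreover,*
$$4n-C\le\lambda_n\le4n-4$$
*and*
$$\frac2n\Big(1-\frac C{4n}\Big)\le\kappa(G_n,S_n)^2\le\kappa(\mathrm{SL}_n(\mathbb Z),\mathcal E_n)^2\le\frac2n .$$

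Thus the spectral gap is determined up to a bounded additive error, and Żuk's bound is asymptotically exact for both families.

**Theorem B.** *For every function $\delta:(0,2]\to(0,1]$ and every $L\ge1$ there is $n_0$ with the following property. If $n\ge n_0$, then every action of $\mathrm{SAut}(F_n)$, $\mathrm{Aut}(F_n)$ or $\mathrm{Out}(F_n)$ by $L$-Lipschitz affine maps on a Banach space with modulus of convexity at least $\delta$ has a fixed point.*

In particular, for each $p\in(1,\infty)$ these groups have the fixed point property on all $L^p$-spaces once $n\ge n_0(p)$. Also, once $n\ge n_0(L)$, their first cohomology vanishes for every Hilbert space representation $\pi$ with $\sup_g\|\pi(g)\|\le L$.

The *product replacement walk* on generating $n$-tuples of a finite group applies a uniformly random element of $S_n$ at each step. Lubotzky and Pak [LP] related it to property (T).

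**Corollary C.** *For all sufficiently large $n$, every nontrivial finite group, and every connected component of its graph of generating $n$-tuples, the product replacement walk has inverse spectral gap $n+O(1)$. The constants are absolute.*

I have not computed $C$ or $n_0$. These theorems improve the known results in all sufficiently large ranks. They do not improve the numerical value $0.18$ in rank five.

### Method and credit

The splitting of $\Delta^2$ according to equal, adjacent and disjoint pairs of indices is from [KKN]. Letting the rank tend to infinity, so that cocycles become local, is the approach of [N2], which I know through the account in [SS]. Sauer and Schesler show that weak limits of transvections are commuting projections in a limiting Hilbert space. Lemmas 1(a) and 3 below are versions of that fact. Related limits appear in Neretin's double coset semigroups [Ne].

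The main new step is Proposition 4, which writes a local cocycle as an approximate coboundary of a sum of vectors attached to single indices. It rests on Lemmas 1(b) and 2, which use no orthogonality and so work in Banach spaces. In Hilbert spaces, the scalar errors are linear in the failure of locality. This is what gives the error $O(1)$ in Theorem A.

## 2. Generators and averages

We usually drop the subscript $n$, and we regard all vector spaces as real.

A *letter* is an element $a=x_i^{\pm1}$. Its *index* is $|a|=i$, and $\bar a=a^{-1}$. Different symbols among $a,b,c,e,f$ denote letters with different indices.

Let $E_{ab}$ send $a$ to $ab$ and fix $x_k$ for $k\ne|a|$. Then $S$ is the set of all $E_{ab}$. The *support* of $E_{ab}$ is $\{|a|,|b|\}$. Let $S_{ij}$ be the set of the eight generators with support $\{i,j\}$, and let $G_I$ be generated by the generators supported in $I$.

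Automorphisms are composed as functions. The following relations are checked on the basis. We have $E_{ab}^{-1}=E_{a\bar b}$, generators with disjoint supports commute, and
$$E_{ab}\text{ commutes with }E_{\bar ac},\ E_{cb}\text{ and }E_{c\bar b},\tag{1}$$
$$E_{bc}E_{ab}=E_{ab}E_{ac}E_{bc}=E_{ab}E_{bc}E_{ac}.\tag{2}$$
The element
$$\sigma_{ab}=E_{\bar ba}E_{ab}E_{b\bar a}\tag{3}$$
sends $a\mapsto b$ and $b\mapsto\bar a$, and fixes the letters of all other indices.

For a letter $a$ of index $i$, define three averages in $\mathbb RG$, each over the $2n-2$ letters $e$ of index different from $i$:
$$r_a=\operatorname{avg}_eE_{ae},\qquad q_a=\operatorname{avg}_eE_{ea},\qquad p_i=\operatorname{avg}_e\sigma_{ae}.$$
The last depends only on $i$, because $\sigma_{ae}=\sigma_{\bar a\bar e}$. For the involution $g^*=g^{-1}$ we have $r_a^*=r_a$, $q_a^*=q_{\bar a}$ and $p_i^*=p_i$. Put
$$M_i=\{r_{x_i},\,r_{\bar x_i},\,q_{x_i},\,q_{\bar x_i}\}.$$

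The group $W$ of signed permutations of the basis acts on $G$ by conjugation, with ${}^wE_{ab}=E_{w(a)w(b)}$. It is transitive on $S$, and on ordered pairs of generators with disjoint supports. Let $W_{(I)}$ be the subgroup fixing every letter with index in $I$. Let $\Gamma=G\rtimes W$ be the abstract semidirect product.

**Symmetrization.** An affine action of $G$ on a Banach space $Y$ gives an affine action of $\Gamma$ on $\ell^2(W;Y)$ by
$$(g\cdot y)_w={}^wg\cdot y_w,\qquad(w'\cdot y)_w=y_{ww'}.$$
The group $W$ acts linearly and fixes the diagonal vectors. If $G$ has no fixed point in $Y$, it has none in $\ell^2(W;Y)$.

## 3. Local vectors

### The two settings

Let $n$ range over an infinite set of integers. For each $n$, let $\Gamma_n$ act by linear isometries on a Banach space $X=X_n$. It acts on $X^*$ so that $\langle g\phi,g\xi\rangle=\langle\phi,\xi\rangle$. We treat two settings at once.

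* **(H)** The $X_n$ are Hilbert spaces, and numbers $1/n\le\varepsilon_n\le3$ are given. A real sequence is *negligible* if it is $O(\varepsilon_n)$.
* **(B)** The $X_n$ and $X_n^*$ are uniformly convex, with a modulus independent of $n$. A real sequence is *negligible* if it tends to $0$.

Both settings are symmetric in $X$ and $X^*$. Vectors and scalars below are sequences indexed by $n$. Named letters, finite index sets and words in the generators do not depend on $n$, and we ignore finitely many $n$ when necessary.

Write $\alpha\approx\alpha'$ if $\alpha-\alpha'$ is negligible. Say that $g$ *almost fixes* $\xi$ if $\|g\xi-\xi\|$ is negligible. Call $\xi$ *small* if $\|\xi\|^2$ is negligible. Finite sums of small vectors are small, and the pairing of two small vectors is negligible.

Let $J:X\to X^*$ be the duality map, defined by $\langle J\xi,\xi\rangle=\|\xi\|^2=\|J\xi\|^2$. It is $\Gamma$-equivariant. In (H) it is the identity. In (B) it is uniformly continuous on bounded sets, uniformly in $n$, by uniform convexity of $X^*$. For bounded $\xi$,
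$$\langle J\xi,(g-1)\xi\rangle\approx0\quad\Longrightarrow\quad(g-1)\xi\text{ is small.}\tag{4}$$
In (H) this is the identity $\|g\xi-\xi\|^2=2\langle\xi,\xi-g\xi\rangle$. In (B) it follows from uniform convexity and $\langle J\xi,\xi+g\xi\rangle\le\|\xi\|\,\|\xi+g\xi\|$.

### Locality

Let $I$ be a finite set of indices. A bounded sequence $\xi$ in $X$ or $X^*$ is **$I$-local** if it is fixed by $W_{(I)}$ and
$$\max\{\|s\xi-\xi\|:\ s\in S,\ \operatorname{supp}s\cap I=\emptyset\}\ \text{ is negligible.}$$
It is *local* if it is $I$-local for some $I$. It *avoids* some given indices, or letters with those indices, if $I$ can be chosen to contain none of them. A *fresh* letter is one whose index lies outside all the finite index sets in use.

The $I$-local vectors form a linear space. Being $I$-local is preserved by $J$, by $G_I$, and by $p_i$ and the elements of $M_i$ for $i\in I$. For the averages, note that they commute with $W_{(I)}$, and that a generator supported outside $I$ commutes with all but four of their $2n-2$ terms.

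For local $\xi,\eta$, write $\xi\sim\eta$ if $\langle\phi,\xi\rangle\approx\langle\phi,\eta\rangle$ for every local $\phi$ in the dual space. Group elements and the averages preserve $\sim$, because their adjoints preserve local vectors. For $T,T'$ in the algebra that they generate, write $T\sim T'$ if $T\xi\sim T'\xi$ for all local $\xi$. This relation respects sums and products.

If $\phi$ and $\xi$ avoid $e$, then
$$\langle\phi,E_{ae}\xi\rangle\approx\langle\phi,r_a\xi\rangle,\qquad\langle\phi,E_{ea}\xi\rangle\approx\langle\phi,q_a\xi\rangle,\qquad\langle\phi,\sigma_{ae}\xi\rangle\approx\langle\phi,p_{|a|}\xi\rangle.\tag{5}$$
Indeed, choose $I$ containing $|a|$ but not $|e|$ such that both vectors are $I$-local. By $W_{(I)}$-invariance, all but $O(1)$ terms of each average equal the left side. Applying (5) repeatedly, we may evaluate a product of averages by giving each factor its own fresh letter.

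**Lemma 1.** *Fix an index $i$.*

*(a) Modulo $\sim$, the four elements of $M_i$ are commuting idempotents.*

*(b) For $\mu\in M_i$ we have $\mu p_i\sim p_i\sim p_i\mu$. For any $a,a'\in\{x_i,\bar x_i\}$ we have $r_aq_{a'}\sim p_i$.*

*Proof.* Let $\phi,\xi$ be local, let $|a|=i$, and let $e,f$ be fresh. Elements of $G_{\{|e|,|f|\}}$ almost fix $\phi$ and $\xi$. They can therefore be deleted from either end of a word $g$ in $\langle\phi,g\xi\rangle$, with negligible error.

(a) Relation (2) gives
$$E_{ef}E_{ae}=E_{ae}E_{af}E_{ef},\qquad E_{fa}E_{ef}=E_{ef}E_{ea}E_{fa},\qquad E_{af}E_{ea}=E_{ea}E_{af}E_{ef}.$$
By (5), these yield $r_a\sim r_a^2$, $q_a\sim q_a^2$ and $r_aq_a\sim q_ar_a$. Inverting the third identity yields $q_{\bar a}r_a\sim r_aq_{\bar a}$. The pairs $r_a,r_{\bar a}$ and $q_a,q_{\bar a}$ commute modulo $\sim$ by (1).

(b) Conjugation by $\sigma_{af}^{\pm1}$ carries $G_{\{i,|e|\}}$ onto $G_{\{|e|,|f|\}}$. Hence, for $h\in G_{\{i,|e|\}}$,
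$$\langle\phi,h\sigma_{af}\xi\rangle\approx\langle\phi,\sigma_{af}\xi\rangle\approx\langle\phi,\sigma_{af}h\xi\rangle.$$
This gives $\mu p_i\sim p_i\sim p_i\mu$ and $p_i^2\sim p_i$. Consequently $T=r_aq_{a'}-p_i$ satisfies $T^2\sim T$.

Put $\eta=r_aq_{a'}\xi$. By (a), $r_a\eta\sim\eta\sim q_{a'}\eta$. Pair these relations with $J\eta$, and apply (5) and (4). We find that $(g-1)\eta$ is small for $g=E_{ae},E_{ea'},E_{\bar ea'}$, and hence also for their inverses. By (3), $(\sigma_{ae}-1)\eta$ is small. Its norm is the same for all but $O(1)$ letters $e$, so $\eta-p_i\eta$ is small.

Now $T\xi\sim\eta-p_i\eta$, so $T\xi$ is equivalent to a small local vector. The same argument in $X^*$, where $T^*\sim r_aq_{\overline{a'}}-p_i$, shows that $T^*\phi$ is equivalent to a small local vector. Therefore
$$\langle\phi,T\xi\rangle\approx\langle\phi,T^2\xi\rangle=\langle T^*\phi,T\xi\rangle\approx0.\qquad\square$$

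**Lemma 2.** *If one of $\phi,\xi$ avoids $a$ and the other avoids $b$, then $\langle\phi,E_{ab}\xi\rangle\approx\langle\phi,\xi\rangle$.*

*Proof.* Since $\langle\phi,E_{ab}\xi\rangle=\langle E_{a\bar b}\phi,\xi\rangle$, we may interchange $X$ and $X^*$. So assume that $\xi$ avoids $a$ and $\phi$ avoids $b$. Let $e,f$ be fresh. By (1) and (2),
$$E_{f\bar a}E_{\bar ae}\,E_{ab}=E_{fb}\,E_{ab}\,E_{f\bar a}E_{\bar ae}.$$
On the right, the first factor almost fixes $\phi$ and the last two almost fix $\xi$. By (5) and Lemma 1,
$$\langle\phi,E_{ab}\xi\rangle\approx\langle\phi,q_{\bar a}r_{\bar a}E_{ab}\xi\rangle\approx\langle\phi,p_{|a|}E_{ab}\xi\rangle\approx\langle\phi,\sigma_{ae}E_{ab}\xi\rangle=\langle\phi,E_{eb}\sigma_{ae}\xi\rangle.$$
Finally, $E_{eb}$ almost fixes $\phi$ and $\sigma_{ae}$ almost fixes $\xi$. $\square$

## 4. The structure of local cocycles

A cocycle is a map $\beta:G\to X$ with $\beta(gh)=\beta(g)+g\beta(h)$. It satisfies
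$$\beta(gh)-\beta(hg)=(g-1)\beta(h)-(h-1)\beta(g).\tag{6}$$
For $s=E_{ab}$, $t=E_{bc}$ and $u=E_{ac}$, relation (2) reads $ts=stu$. Thus every cocycle satisfies
$$(t-1)\beta(s)-(s-1)\beta(t)=st\,\beta(u)=-ts\,\beta(u^{-1}).\tag{7}$$

Call a sequence of cocycles **admissible** if

* $\beta({}^wg)=w\beta(g)$ for all $w\in W$ and $g\in G$;
* $\|\beta(s)\|=1$ for all $s\in S$;
* $\|(t-1)\beta(s)\|$ is negligible for generators $s,t$ with disjoint supports.

By the first condition, the last norm does not depend on the pair $(s,t)$.

Fix an admissible $\beta$ and extend it linearly to $\mathbb RG$. Then $\beta(g)$ is $I$-local for $g\in G_I$, and $\beta(\mu)$ is $\{i\}$-local for $\mu\in M_i$. Moreover,
$$\langle\phi,\beta(E_{ab})\rangle\approx\begin{cases}\langle\phi,\beta(r_a)\rangle&\text{if $\phi$ avoids $b$,}\\ \langle\phi,\beta(q_b)\rangle&\text{if $\phi$ avoids $a$,}\\ 0&\text{if $\phi$ avoids $a$ and $b$.}\end{cases}\tag{8}$$
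The first two statements are proved like (5). For the third, the sign change at $|b|$ fixes $\phi$ and inverts $s=E_{ab}$. Hence
$$\langle\phi,\beta(s)\rangle=\langle\phi,\beta(s^{-1})\rangle=-\langle s\phi,\beta(s)\rangle\approx-\langle\phi,\beta(s)\rangle.$$

**Lemma 3.** *For $\mu,\nu\in M_i$ we have $\mu\beta(\mu)\sim0$ and $(\mu-1)\beta(\nu)\sim(\nu-1)\beta(\mu)$.*

*Proof.* Pair (7) with a local $\phi$. Take one of $a,b,c$ to be either letter of index $i$, and take the other two to be fresh. We use (5) and (8) to pass to averages.

*Case $|a|=i$.* The first term on the left of (7) contributes negligibly, because $t$ almost fixes $\phi$. So does the second, by Lemma 2, because $\phi$ avoids $b$ and $\beta(t)$ avoids $a$. Hence
$$0\approx\langle\phi,ts\beta(u^{-1})\rangle\approx\langle\phi,s\beta(u^{-1})\rangle\approx\langle\phi,r_a\beta(r_a)\rangle.$$

*Case $|c|=i$.* The second term contributes negligibly, because $s$ almost fixes $\phi$. So does the first, by Lemma 2, because $\phi$ avoids $b$ and $\beta(s)$ avoids $c$. Hence
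$$0\approx\langle\phi,st\beta(u)\rangle\approx\langle\phi,t\beta(u)\rangle\approx\langle\phi,q_c\beta(q_c)\rangle.$$
These two cases prove the first assertion.

*Case $|b|=i$.* Here $\beta(u)$ avoids $b$, $s^{-1}\phi$ avoids $c$, and $\phi$ avoids $a$ and $c$. Two applications of Lemma 2, followed by (8), give
$$\langle\phi,st\beta(u)\rangle\approx\langle\phi,s\beta(u)\rangle\approx\langle\phi,\beta(u)\rangle\approx0.$$
So (7) yields the second assertion for the pair $r_b,q_b$.

In the same case, $s^{-1}t^{-1}=u^{-1}t^{-1}s^{-1}$ gives $\beta(s^{-1}t^{-1})=\beta(u^{-1})+u^{-1}\beta(t^{-1}s^{-1})$. Hence
$$\langle\phi,\beta(s^{-1}t^{-1})\rangle\approx\langle\phi,\beta(t^{-1}s^{-1})\rangle.$$
By (6), this is the second assertion for $r_b,q_{\bar b}$. For the pairs $r_b,r_{\bar b}$ and $q_b,q_{\bar b}$, it follows from (1) and (6). $\square$

List $M_i$ as $\mu_1,\dots,\mu_4$ in the order of its definition, and put
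$$v_i=-\sum_{k=1}^4\mu_1\cdots\mu_{k-1}\,\beta(\mu_k).$$
The vector $v_i$ is $\{i\}$-local. The unsigned permutations in $W$ permute the $v_i$ as they permute the indices. For $\mu\in M_i$, Lemmas 1 and 3 give
$$(\mu-1)v_i\sim-\sum_k\mu_1\cdots\mu_{k-1}(\mu_k-1)\beta(\mu)=(1-\mu_1\mu_2\mu_3\mu_4)\beta(\mu)\sim\beta(\mu).\tag{9}$$
They also give $p_i\beta(\mu)\sim p_i\mu\beta(\mu)\sim0$, and therefore
$$p_iv_i\sim0.\tag{10}$$

**Proposition 4.** *For $s\in S_{ij}$ put $z(s)=\beta(s)-(s-1)(v_i+v_j)$.*

*(a) If $\phi$ avoids $i$ or avoids $j$, then $\langle\phi,z(s)\rangle\approx0$.*

*(b) The vector $z(s)$ is small.*

*Proof.* (a) Let $s=E_{ab}$. If $\phi$ avoids $b$, then $\langle\phi,(s-1)v_{|b|}\rangle\approx0$ by Lemma 2. By (5), (8) and (9),
$$\langle\phi,z(s)\rangle\approx\langle\phi,\ \beta(r_a)-(r_a-1)v_{|a|}\rangle\approx0.$$
If $\phi$ avoids $a$, Lemma 2 removes the term with $v_{|a|}$ instead, and
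$$\langle\phi,z(s)\rangle\approx\langle\phi,\ \beta(q_b)-(q_b-1)v_{|b|}\rangle\approx0.$$

(b) Take $s,t,u$ as in (7), and apply (7) to the cocycle $g\mapsto\beta(g)-(g-1)(v_{|a|}+v_{|b|}+v_{|c|})$. Up to vectors of negligible norm, we get
$$(t-1)z(s)-(s-1)z(t)=st\,z(u)=-ts\,z(u^{-1}).\tag{11}$$
Note that $z(u^{\pm1})$ avoids $b$.

First pair (11) with $\phi=Jz(s)$. Both $\phi$ and $s^{-1}\phi$ avoid $c$, so $\langle\phi,(s-1)z(t)\rangle\approx0$ by (a). By Lemma 2 and (a),
$$\langle s^{-1}\phi,t\,z(u)\rangle\approx\langle s^{-1}\phi,z(u)\rangle\approx0.$$
Hence $\langle Jz(s),(t-1)z(s)\rangle\approx0$, and $(t-1)z(s)$ is small by (4).

Next pair (11) with $\psi=Jz(t)$. Both $\psi$ and $t^{-1}\psi$ avoid $a$, so $\langle\psi,(t-1)z(s)\rangle\approx0$ by (a). By Lemma 2 and (a),
$$\langle t^{-1}\psi,s\,z(u^{-1})\rangle\approx\langle t^{-1}\psi,z(u^{-1})\rangle\approx0.$$
Hence $(s-1)z(t)$ is small by (4).

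Now (11) shows that $z(u)$ is small. The generator $u$ was arbitrary. $\square$

## 5. Proofs of Theorem A and Corollary C

### The operator inequality

Suppose that no constant $C$ gives $\Delta^2\ge(4n-C)\Delta$. The inequality is trivial when $C\ge4n$. So for infinitely many $n$ there is a vector $\xi_n$ in a unitary representation of $G_n$, with $\langle\Delta\xi_n,\xi_n\rangle>0$, such that
$$R_n=\frac{\|\Delta\xi_n\|^2}{\langle\Delta\xi_n,\xi_n\rangle}\qquad\text{satisfies}\qquad4n-R_n\to\infty.\tag{12}$$

Symmetrize, and let $o$ be the diagonal vector with entries $\xi_n$. It is fixed by $W$. It has the same ratio $R_n$, since $\Delta$ is $W$-invariant. Scale $o$ so that $\beta(g)=go-o$ has $\|\beta(s)\|=1$ for $s\in S$. For generators $s,t$ with disjoint supports, put
$$\theta=\|(t-1)\beta(s)\|\le2,\qquad\varepsilon_n=\theta+1/n.$$
With this choice we are in setting (H), and $\beta$ is admissible.

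Put
$$d_{ij}=\sum_{s\in S_{ij}}(1-s)o=\frac12\sum_{s\in S_{ij}}(1-s)^*(1-s)o,\qquad D_i=\sum_{\mu\in M_i}(1-\mu).$$
The operator $D_i$ is self-adjoint. If $\phi$ avoids $j$, then (8) replaces the eight generators in $S_{ij}$ by the four elements of $M_i$, each taken twice. With (9), this gives
$$\langle\phi,d_{ij}\rangle\approx2\langle\phi,D_iv_i\rangle\qquad\text{if $\phi$ avoids $j$.}\tag{13}$$
Write $D=D_1$ and $v=v_1$. Applying (13) twice,
$$\langle d_{12},d_{13}\rangle\approx4\|Dv\|^2.\tag{14}$$

**Step 1: $\langle Dv,v\rangle\approx1$.** For $s\in S_{12}$ we have $s^{-1}z(s)=-z(s^{-1})$. So the two parts of Proposition 4 give
$$\langle\beta(s),z(s)\rangle=\|z(s)\|^2-\langle v_1+v_2,\ z(s)+z(s^{-1})\rangle\approx0.$$
Using (13) and permutation symmetry, we obtain
$$8=\sum_{s\in S_{12}}\|\beta(s)\|^2\approx\sum_{s\in S_{12}}\langle\beta(s),(s-1)(v_1+v_2)\rangle=2\langle d_{12},v_1+v_2\rangle\approx8\langle Dv,v\rangle.$$

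**Step 2: $\|Dv\|^2\ge2\langle Dv,v\rangle-O(\varepsilon_n)$.** For $A\subseteq M_1$ put
$$\Pi_A=\prod_{\mu\in A}(1-\mu)\prod_{\mu\in M_1\setminus A}\mu.$$
By Lemma 1(a), $\sum_A\Pi_A\sim1$ and $D\Pi_A\sim|A|\,\Pi_A$. If $A=\{\mu\}$, then $M_1\setminus A$ contains both an $r$ and a $q$. In that case Lemma 1(b) gives $\Pi_A\sim(1-\mu)p_1\sim0$.

It follows that $P(D)\sim0$ for every polynomial $P$ vanishing at $0,2,3,4$. Choose a real polynomial $Q$ with $Q(k)^2=k(k-2)$ at these four points. Then
$$\|Dv\|^2-2\langle Dv,v\rangle\approx\|Q(D)v\|^2\ge0.$$

**Step 3: summation.** By (14) and the two steps, there is a constant $K\geq0$, independent of $n$, such that
$$\langle d_{12},d_{13}\rangle\ge8-K(\theta+1/n).$$
Since $S_{12}$ commutes with $S_{34}$, we also have exactly
$$\langle d_{12},d_{34}\rangle=\frac14\sum_{s\in S_{12},\,t\in S_{34}}\|(1-t)(1-s)o\|^2=16\theta^2.$$
Now $\Delta o=\sum_{i<j}d_{ij}$ and $\langle\Delta o,o\rangle=|S|/2=4\binom n2$. By symmetry,
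$$4R_n=\|d_{12}\|^2+2(n-2)\langle d_{12},d_{13}\rangle+\binom{n-2}2\langle d_{12},d_{34}\rangle.$$
Put $y=(n-2)\theta$. For $n\ge4$ we have $2(n-3)\ge n-2$, and so
$$R_n\ge4(n-2)-\frac K2-\frac K2\,y+y^2\ge4(n-2)-\frac K2-\frac{K^2}{16}.$$
This contradicts (12), and proves the operator inequality.

### The remaining bounds in Theorem A

If $4n>C$, the operator inequality confines the spectrum of $\Delta$ to $\{0\}\cup[4n-C,\infty)$. The kernel of $\Delta$ consists of the invariant vectors. Hence $\lambda_n\ge4n-C$, and
$$\kappa(G_n,S_n)^2\ge\frac{4n-C}{2n(n-1)}\ge\frac2n\Big(1-\frac C{4n}\Big).$$
If $4n\le C$, the lower bounds in the theorem are trivial. Kazhdan constants do not decrease on passing to a quotient, which gives the comparison with $\mathrm{SL}_n(\mathbb Z)$.

For the upper bounds we use Żuk's example $\ell^2(\mathbb Z^n\setminus\{0\})$, which has no nonzero invariant vectors. Let $\chi_i$ be the indicator function of the $i$-th standard basis vector. Each element of $\mathcal E_n$ moves the unit vector $n^{-1/2}\sum_i\chi_i$ by exactly $\sqrt{2/n}$. Exactly $4(n-1)$ elements of $S_n$ move $\chi_1$, each to an orthogonal vector, so $\langle\Delta\chi_1,\chi_1\rangle=4n-4$. $\square$

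### Proof of Corollary C

A component $\Omega$ is an orbit of $G_n$ on tuples $(h_1,\dots,h_n)$, and the transition operator is $1-\Delta/|S|$. By Theorem A its spectral gap $\gamma$, that is, one minus the second largest eigenvalue, is at least $(4n-C)/|S|$.

Since the group is nontrivial, $h_1$ is not constant on $\Omega$. Choose a real unit vector $F\in\ell^2(\Omega)$ of mean zero that depends only on $h_1$. It is fixed by every $E_{ab}$ with $|a|\ne1$.

Fix $a$ of index $1$. Conjugating by $G_{\{2,\dots,n\}}$ shows that $\tau=\langle E_{ae}F,F\rangle$ does not depend on $e$. By (2), $E_{a\bar f}E_{ae}$ is conjugate to $E_{a\bar f}$ by an element of that subgroup, so also $\langle E_{ae}F,E_{af}F\rangle=\tau$. Thus
$$0\le\Big\|\sum_{j=2}^nE_{ax_j}F\Big\|^2=(n-1)\big(1+(n-2)\tau\big).$$
So $1-\tau\le\frac{n-1}{n-2}$ for both choices of $a$, and $\langle\Delta F,F\rangle\le4(n-1)^2/(n-2)$. We conclude that
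$$\frac{4n-C}{4n(n-1)}\le\gamma\le\frac{n-1}{n(n-2)},$$
and hence $1/\gamma=n+O(1)$. $\square$

## 6. Proof of Theorem B

We use three published facts.

1. An $\ell^2$-sum of Banach spaces with a common modulus of convexity is uniformly convex (Day [D]).
2. A uniformly bounded group of linear operators on a uniformly convex space preserves an equivalent norm that is both uniformly convex and uniformly smooth [BFGM, Proposition 2.3].
3. If $\rho\ge0$ is continuous on a complete metric space and $\eta>0$, there is a point $o$ with $\rho(y)\ge\rho(o)-\eta\,d(y,o)$ for all $y$ (Ekeland [E]).

It suffices to treat $G_n$. Indeed, a $G_n$-fixed point has an $\mathrm{Aut}(F_n)$-orbit of at most two points, and their midpoint is fixed. The group $\mathrm{Out}(F_n)$ is a quotient of $\mathrm{Aut}(F_n)$.

Suppose that, for fixed $\delta$ and $L$ and infinitely many $n$, the group $G_n$ has an action as in the theorem on a space $Y_n$, with no fixed point. Symmetrize to get an action of $\Gamma_n$ on $X_n=\ell^2(W_n;Y_n)$.

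By Fact 1, the $\ell^2$-sum of all the $X_n$ is uniformly convex. The linear parts define a uniformly bounded representation of $\bigoplus_n\Gamma_n$ on it. Renorm it by Fact 2, and restrict the new norm to each $X_n$. The actions are now isometric. The $X_n$ have common moduli of convexity and smoothness, so we are in setting (B). We write $g\cdot y$ for the affine action and $g\xi$ for its linear part.

**Step 1: a base point.** On the closed subspace of $W$-fixed vectors, $\rho(y)=\|s\cdot y-y\|$ does not depend on $s\in S$. It is positive because $G$ has no fixed point. Choose $o$ in this subspace by Fact 3 with $\eta=n^{-2}$, and put
$$\beta(g)=\frac{g\cdot o-o}{\rho(o)},\qquad\Phi=\sum_{s\in S}(s^{-1}-1)J\beta(s).$$
Then $\beta$ is a $W$-equivariant cocycle with $\|\beta(s)\|=1$, and $\Phi\in X^*$ is $W$-invariant.

For $W$-fixed $\xi$ and $\tau>0$, the choice of $o$ gives
$$\|\beta(s)+\tau(s-1)\xi\|\ge1-\tau n^{-2}\|\xi\|.$$
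Differentiating at $\tau=0$ and summing over $S$, we get $\langle\Phi,\xi\rangle\ge-4\|\xi\|$. Averaging over $W$ extends this to all $\xi$. Thus
$$\|\Phi\|\le4.\tag{15}$$

**Step 2: $\beta$ is admissible.** If $g\in G_I$ and $s\in S$ is supported outside $I$, then (6) gives
$$\langle J\beta(s),(s-1)\beta(g)\rangle=\langle J\beta(s),(g-1)\beta(s)\rangle\le0.\tag{16}$$
Take $g=t\in S$ and expand $\langle\Phi,\beta(t)\rangle\ge-4$ as a sum over $s$. The $4(n-2)(n-3)$ terms with support disjoint from that of $t$ are equal and nonpositive. The remaining terms total $O(n)$. Hence $\langle J\beta(s),(t-1)\beta(s)\rangle=O(1/n)$ for disjoint supports. By (4), $\beta$ is admissible.

Let $v_i$ be the vectors of Section 4. In setting (B), small vectors tend to zero in norm. So Proposition 4 and the cocycle identity give
$$\Big\|\beta(g)-(g-1)\sum_{j\in I}v_j\Big\|\to0\qquad\text{for each }g\in G_I.\tag{17}$$

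**Step 3: an inequality for every $g$.** Put
$$\phi_{ij}=\sum_{s\in S_{ij}}(s^{-1}-1)J\beta(s),\qquad\phi_i=\frac1{n-1}\sum_{j\ne i}\phi_{ij}.$$
The vector $\phi_i$ is $\{i\}$-local. Indeed, it is bounded and fixed by $W_{(\{i\})}$, and a generator supported outside $\{i\}$ almost fixes all but two of the $\phi_{ij}$, uniformly by symmetry.

For $g\in G_I$, expand $\langle\Phi,\beta(g)\rangle$ using $\Phi=\sum_{i<j}\phi_{ij}$. Pairs disjoint from $I$ contribute at most $0$, by (16). The other pairs contribute $(n-1)\sum_{i\in I}\langle\phi_i,\beta(g)\rangle+O(1)$. So (15) implies
$$\sum_{i\in I}\langle\phi_i,\beta(g)\rangle\ge-O(1/n).\tag{18}$$

**Step 4: the pairings $\langle\phi_i,v_j\rangle$.** By (17) and permutation symmetry,
$$8=\sum_{s\in S_{12}}\langle J\beta(s),\beta(s)\rangle\approx\langle\phi_{12},v_1+v_2\rangle=2\langle\phi_1,v_1\rangle.$$
Hence $\langle\phi_i,v_i\rangle\approx4$ for every $i$.

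If $\phi$ avoids $j$ and $e$ is fresh, then $\sigma_{x_je}$ almost fixes $\phi$. So (5) and (10) give
$$\langle\phi,v_j\rangle\approx\langle\phi,p_jv_j\rangle\approx0\qquad\text{if $\phi$ avoids $j$.}\tag{19}$$
In particular, $\langle\phi_i,v_j\rangle\approx0$ for $i\ne j$.

**Step 5: an element that violates (18).** Write $E_{ij}=E_{x_ix_j}$, and take
$$I=\{1,2,3,4\},\qquad g=(E_{12}E_{34})(E_{23}E_{41}).$$
We claim that $\langle\phi_i,gv_j\rangle\approx0$ for all $i,j\in I$.

Let $s$ be the factor in the first bracket whose support contains $i$. Let $t$ be the factor in the second bracket whose support contains $j$. The factors within each bracket commute, so locality gives
$$\langle\phi_i,gv_j\rangle\approx\langle\phi_i,st\,v_j\rangle.$$
The supports of $s$ and $t$ meet in exactly one index $k$. There are three cases.

* If $j\ne k$, then $t$ has support $\{j,k\}$, the vector $s^{-1}\phi_i$ avoids $j$, and $v_j$ avoids $k$. Lemma 2 and (19) give $\langle s^{-1}\phi_i,tv_j\rangle\approx\langle s^{-1}\phi_i,v_j\rangle\approx0$.
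* If $j=k\ne i$, then $s$ has support $\{i,k\}$, the vector $\phi_i$ avoids $k$, and $tv_k$ avoids $i$. Also $t$ almost fixes $\phi_i$. Lemma 2 and (19) give $\langle\phi_i,stv_k\rangle\approx\langle\phi_i,tv_k\rangle\approx\langle\phi_i,v_k\rangle\approx0$.
* If $i=j=k$, then $\{s,t\}=\{E_{kl},E_{mk}\}$ with $k,l,m$ distinct. Now (5), Lemma 1 and (10) give $\langle\phi_k,stv_k\rangle\approx\langle\phi_k,r_{x_k}q_{x_k}v_k\rangle\approx\langle\phi_k,p_kv_k\rangle\approx0$.

This proves the claim. With (17) and Step 4, it gives
$$\sum_{i\in I}\langle\phi_i,\beta(g)\rangle\approx\sum_{i,j\in I}\langle\phi_i,(g-1)v_j\rangle\approx-16.$$
This contradicts (18), and Theorem B follows. $\square$
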